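\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}\newcommand{\fe}{\mathfrak e}
\newcommand{\fB}{\mathfrak B}\newcommand{\fE}{\mathfrak E}
\newcommand{\fL}{\mathfrak L}\newcommand{\one}{\mathbf 1}
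\newcommand{\ba}{\mathbf a}\newcommand{\be}{\mathbf e}
\newcommand{\DD}{\mathbb D}\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\cone}{cone}\DeclareMathOperator{\fib}{fib}

\begin{document}

\title{Spin Verlinde spaces in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve of genus $g\ge2$ over an algebraically closed field $k$, with canonical bundle $K$ and Jacobian $J$. For a line bundle $\xi$ let $\cM^\xi(\Spin_m)$ be the stack of special Clifford bundles with spinor norm $\xi$. Up to isomorphism there are two such stacks, $\cM^\pm(\Spin_m)$, according to the parity of $\deg\xi$. Each carries a Pfaffian line bundle $\cP$, whose square $\Theta$ is the theta bundle of the orthogonal representation.

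Over $\mathbb C$, Oxbury \cite{O} deduced from the Verlinde formula (then conjectural for $\cM^-$) that for $m\ge5$
\begin{equation}\label{ox}
h^0(\cM^\pm(\Spin_m),\Theta)=\sum_{\eta\in J[2]}h^0_\pm(P_\eta,m\Xi_\eta)+\sum_{\eta\ne0}h^0_\pm(P_\eta^-,m\Xi_\eta).
\end{equation}
Here $P_\eta$, $P_\eta^-$ are the Prym varieties of the double cover given by $\eta$, $P_0$ is the Jacobian, and the second sum is omitted for odd $m$. He also constructed linear maps which should account for this identity. Pauly and Ramanan \cite{PR} proved that they are isomorphisms; see also \cite{Bea,MZ}. Level one is treated in \cite{Bel,MW}. At higher level a duality between $\Spin_m$ and $O_n$ is familiar in physics \cite{CHS}, and \cite{MW} gives negative results on a duality between two odd spin groups. All this work is in characteristic zero.

In characteristic two most of the Prym varieties are missing, and $J[2]$ is not reduced. In this paper we find what takes their place, and prove the resulting duality for every curve, every $m\ge5$ and every level.

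Our starting point is that a quadratic form tensored with a symmetric \emph{bilinear} form is a quadratic form. So let $\cB_n$ be the stack of semistable vector bundles $W$ of rank $n$ with a nondegenerate symmetric bilinear form $b:\Sym^2W\to K$. We give it its natural derived structure: locally its structure sheaf is the Koszul complex of its equations. When $m$ is odd we add to the data a linear form $\lambda:W\to K$ whose Frobenius pull-back is the Cartier operator applied to $b(w,w)$. This changes the structure sheaf but not the set of points. Precise definitions are in section \ref{stacks}. Put
$$
r=[m/2],\qquad D(F)=(\det\RG(C,F))^{-1},\qquad M_\xi=D(W)^{r-1}\otimes D(W\otimes\xi).
$$

\begin{theo}\label{main}
Let $m\ge5$ and $n\ge1$. Suppose that $k$ has characteristic two, or that $m$ is even. Then for every $\xi$ there is an isomorphism of finite-dimensional spaces
$$
H^0(\cM^\xi(\Spin_m),\cP^n)^\vee\ \cong\ H^0(\cB_n,M_\xi),
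$$
induced by the kernel $\sigma$ of section \ref{kernel}. For even $m$ this kernel is the Pfaffian of the tensor product of a quadratic and a bilinear bundle. Moreover $H^i(\cB_n,M_\xi)=0$ for $i>0$.
\end{theo}

Away from characteristic two, $\cB_n$ is an ordinary smooth stack, and $\cB_2$ is made of the Jacobian and the Pryms. Thus for even $m$ and $n=2$ one recovers (\ref{ox}) and the theorem of Pauly and Ramanan, without using the Verlinde formula. In characteristic two an alternating form is symmetric, so $\cB_2$ contains the whole moduli stack of semistable rank two bundles with determinant $K$. This component supplies the leading term of the formula replacing (\ref{ox}).

\begin{theo}\label{asym}
In characteristic two, as $m\to\infty$,
$$
h^0(\cM^\pm(\Spin_m),\Theta)=h^0(\mathcal{SU}_C(2),\mathcal L^{[m/2]})+O(m^{3g-4}),
$$
where $\mathcal L$ is the theta bundle on the moduli space $\mathcal{SU}_C(2)$.
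\end{theo}

The order of growth is therefore exactly $m^{3g-3}$, whereas the right-hand side of (\ref{ox}) has order $m^g$.

We do not treat odd $m$ in characteristics other than two. We also expect that $H^{-i}(\cB_n,M_\xi)$ is dual to $H^i(\cM^\xi(\Spin_m),\cP^n)$ for $i>0$, but we do not prove this.

Sections 2--4 express each side of theorem \ref{main} as the cohomology of a polynomial functor on a stack of sheaves with no form. Section 5 constructs the duality between these groups and inverts it by integration over a Quot scheme. Section 6 contains examples and the proof of theorem \ref{asym}.

The use of a Quot scheme, and of an auxiliary abelian theta factor, comes from the proof of strange duality for vector bundles by Marian and Oprea \cite{MO}, which builds on work of Belkale. They count points and compare with the Verlinde formula. No such count is available here, and we use instead a trace identity in the spirit of Scheja and Storch \cite{SS}. The weight argument of section \ref{weights} is the method of Teleman \cite{T}, extended to derived stacks by Halpern-Leistner \cite{HL}.

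\medskip\noindent\emph{Conventions.} We fix a point $p\in C$ and a theta characteristic $\kappa$. For a family $F$ on $C$, $\RG(F)$ is its direct image on the base. Isomorphisms of line bundles are taken up to constant one-dimensional spaces. Derived stacks are modelled on simplicial commutative rings, and `connective' means concentrated in degrees $\le0$. On complexes, $\Sym^i$ and $\Lambda^i$ are the derived functors. We use the d\'ecalage formulae $\Sym^i(V[1])=\Lambda^i(V)[i]$ and $\Lambda^i(V[1])=\Gamma^i(V)[i]$ of \cite[I.4.3.2]{I}, where $\Gamma^i$ is the divided power. In characteristic two, $V^{(2)}$ is the pull-back of $V$ by the absolute Frobenius.

\section{Clifford bundles}

Let $\cA^d_m$ be the stack of bundles for the special Clifford group $SC_m$ whose spinor norm has degree $d$. It is smooth and connected. We write $E$ for the associated quadratic bundle of rank $m$. Twisting by a line bundle $\alpha$ does not change $E$, and identifies $\cM^\xi$ with $\cM^{\xi\alpha^2}$. So we may take $d=\deg\xi$ as large as we wish.

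\subsection{The Pfaffian bundle}

We recall the standard construction (\cite{Mu}, \cite[\S7]{LS}) in a form which does not divide by 2. Let $F$ be a family of bundles of even rank with a nondegenerate $K$-valued quadratic form. For a large divisor $\Delta$, the residue gives a quadratic form on $H^0(F(\Delta)/F(-\Delta))$, with Lagrangian subbundles $L_1=H^0(F(\Delta))$ and $L_2=H^0(F/F(-\Delta))$. If $Cl$ is its Clifford algebra, then
$$
\Pf(F)=Cl/(L_1\,Cl+Cl\,L_2)
$$
is a line bundle with square $D(F)$.

If the base is smooth and $F'\subset F$ is a Lagrangian subbundle, then $\Pf(F)\cong D(F/F')$. Indeed, line bundles on a smooth base are constant along $\mathbb A^1$, so one may scale the extension to a split one. There the spinor module is an exterior algebra and the formula is immediate.

For even $m$, $\cP=\Pf(E\otimes\kappa)$. For odd $m$, $\cP$ is pulled back along $SC_m\subset SC_{m+1}$.

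\subsection{Pure spinors}

Let $S$ be the spin representation, or a half-spin representation if $m$ is even. The stabiliser of a pure spinor in $SC_m$ maps isomorphically to the stabiliser in $SO_m$ of a maximal isotropic subspace $Q^\vee$. On it the spinor norm is the character $\det Q$. Its Levi factor is $GL(Q)$, and its unipotent radical is $\Lambda^2Q^\vee$ for even $m$. For odd $m$ in characteristic two the radical is the additive group
\begin{equation}\label{unip}
\{(a,\beta)\in Q^\vee\oplus(\Sym^2Q)^\vee\ :\ \beta(z,z)=a(z)^2\text{ for }z\in Q\}.
\end{equation}

Let $\cS^d_m$ be the stack of bundles in $\cA^d_m$ with a nowhere vanishing pure section of the spinor bundle. It is also the stack of quadratic bundles $E$ with a maximal isotropic subbundle $Q^\vee$, where $\deg Q=d$. It is smooth, with connected fibres, over the stack of vector bundles $Q$ of rank $r$ and degree $d$. On it
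\begin{equation}\label{PQ}
\Nm=\det Q,\qquad \cP\cong D(Q\otimes\kappa).
\end{equation}

\begin{prop}\label{descent}
Let $m\ge5$ and $d\gg0$. If $L$ is a line bundle on $\cA_m^d$ on which scalar automorphisms act trivially, then $H^0(\cA^d_m,L)=H^0(\cS^d_m,L)$.
\end{prop}

\begin{proof}
Rescaling the spinor is induced by a scalar automorphism, so we may replace $\cS^d_m$ by its quotient $\overline\cS{}^d_m$ by rescaling. Call a morphism $f$ \emph{Stein} if $f_*\cO=\cO$. This property is preserved by composition and by smooth base change. We show by induction on $m$ that $\overline\cS{}^d_m\to\cA^d_m$ is Stein.

For a morphism of smooth connected stacks it is enough to check the property outside a closed subset of codimension two in the target. We fix a quasi-compact open $\cA^\circ\subset\cA^d_m$ with complement of codimension $\ge2$. By twisting, we may suppose that the family of bundles $E$ it parametrises depends only on the parity of $d$.

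If $m=5$ or $6$, then $S$ has dimension 4 and every nonzero spinor is pure. Over $\cA^\circ$ the spinor bundles, of slope $d/2$, are globally generated and have no $H^1$. So $\overline\cS{}^d_m$ is there the complement of a subset of codimension $\ge3$ in a projective bundle, and the assertion follows.

Let $m\ge7$, and let $A$ be a line bundle of degree $t=\lceil d/r\rceil+2g$. Let $\cI$ be the stack of Clifford bundles with a nowhere vanishing isotropic section $v$ of $E\otimes A$. This is a stack of parabolic reductions. Whatever the degree of $A$, it is smooth and connected, of dimension $\dim\cA^d_m+e$, where
$$
e=(m-2)t+(m-1)(1-g)=\chi(E\otimes A)-\chi(A^2).
$$
Over $\cA^\circ$ it is open in the cone of all isotropic sections, which is cut out of the vector bundle $H^0(E\otimes A)$ by $h^0(A^2)$ quadrics. Apply the dimension formula to the twists of $A$ by divisors of degree $-u$. It shows that nonzero sections with $u$ zeros form a locus of relative dimension at most $e-(m-3)u$. The zero section has relative dimension $0\le e-2$. So the cone is a local complete intersection, and the complement of $\cI$ in it has codimension $\ge2$. Functions on $\cI$ therefore extend to the cone, and those of degree zero come from the base. Hence $\overline\cI=\cI/\mathbb G_m\to\cA^d_m$ is Stein.

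The stabiliser of an isotropic line has Levi factor $SC_{m-2}\times\mathbb G_m$. We choose the second factor to act trivially on the subspace of $S$ killed by the line, which is a (half-)spin representation of the first factor. This gives a smooth morphism $\overline\cI\to\cA^{d-t}_{m-2}$, and $d-t\gg0$. By induction
$$
\cS'=\overline\cI\times_{\cA^{d-t}_{m-2}}\overline\cS{}^{d-t}_{m-2}\longrightarrow\cA^d_m
$$
is Stein. Now $\cS'$ parametrises flags $A^{-1}\subset Q^\vee\subset E$, so this morphism factors through $\overline\cS{}^d_m$. Moreover $\cS'\to\overline\cS{}^d_m$ is dominant, since $Q^\vee\otimes A$ is globally generated when $Q$ is semistable. So the direct image of $\cO$ from $\overline\cS{}^d_m$ embeds in that from $\cS'$, which is $\cO$.
\end{proof}

\section{Bilinear bundles}

\subsection{An algebraic duality}

The following device lets us treat both parities of $m$ together. In characteristic two, a \emph{triple} on a derived base is $x=(\fa,\fe,u)$, where $\fa,\fe$ are perfect complexes and $u:\fa^{(2)}\to\fe$. If $\fa$ and $\fe$ are connective we put
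$$
R(x)=\Sym\fa\otimes_{\Sym\fa^{(2)}}\Sym\fe=\bigoplus_{N\ge0}R_N(x).
$$
The tensor product is derived and uses the squaring map $\fa^{(2)}\to\Sym^2\fa$. The grading gives $\fa$ weight 1 and $\fe$ weight 2. A point of $\Spec R(x)$ is a morphism from $x$ to $\one=(\cO,\cO,\mathrm{id})$, so $R$ preserves colimits.

We have $R(\fa,0,0)=\bigoplus\Lambda^i\fa$. Hence $R_N(x)$ has a finite filtration with quotients $\Lambda^i\fa\otimes\Sym^j\fe$, $i+2j=N$, and in particular it is perfect. Define the dual triple
$$
x^*=(\fa^\vee[1],\ \cone(u)^\vee[2],\ u^*),
$$
where $u^*$ is the transpose of $\cone(u)\to\fa^{(2)}[1]$. In other characteristics we allow only triples with $\fa=0$, and $R(x)=\Sym\fe$.

\begin{lemm}\label{dual}
If $\fa$, $\fe$ and $\cone(u)$ have Tor-amplitude in $[-1,0]$, there is a natural perfect pairing $R_N(x)\otimes R_N(x^*)\to\cO[N]$.
\end{lemm}

\begin{proof}
If $\fa=0$ this is d\'ecalage: $\Sym^j(\fe^\vee[2])=(\Sym^j\fe)^\vee[2j]$.

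In general put $\ba=(\cO,0,0)$ and $\be=(0,\cO,0)$, so that there is a triangle $\be\to\one\to\ba$. We have $\one^*=\ba[1]$, and over $k$
$$
R(\one^*)=k\otimes_{k[z]/z^2}k .
$$
By the bar complex, this has one basis element $\epsilon_N$ in each weight $N$, lying in degree $-N$. They satisfy $\epsilon_i\epsilon_j=\binom{i+j}{i}\epsilon_{i+j}$, and the diagonal of $\one^*$ induces $\epsilon_N\mapsto\sum\epsilon_i\otimes\epsilon_{N-i}$.

Over $\Spec R(x)$, dualise the universal morphism $x\to\one$ and apply $R_N$. By homogeneity the image of $\epsilon_N$ is a map
$$
c_N:\cO[N]\to R_N(x)\otimes R_N(x^*).
$$
It suffices to show that $c_N$ is nondegenerate at geometric points. The formula for the diagonal shows that $\sum c_N$ is multiplicative in direct sums. Over an algebraically closed field a triple is a complex of representations of the quiver $\bullet\to\bullet$. By our hypothesis it is thus a sum of copies of $\one$, $\one[1]$, $\ba$, $\be[1]$ and $\be$. We consider these in turn.

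For $x=\one$, $R(x)=k[z]$, and at $z=1$ the universal morphism is the identity. So $c_N=z^N\otimes\epsilon_N$.

The triples $\one[1]$ and $\ba$ are dual to each other, and their algebras have weights 0 and 1 only. As $R_1(x)=\fa$, the map $c_1$ is the coevaluation.

For $x=\be[1]=x^*$ only weights 0 and 2 occur. The natural map $R_2\to\cone(u)$ has fibre $\Sym^2\fa$, so it is an isomorphism both for $x^*$ and for $\one^*$. Hence $c_2$ is again the coevaluation.

For $x=\be$, $R(x)$ is a polynomial ring on a generator of weight 2. When that generator equals 1, the morphism $\one^*\to x^*=\be[2]$ has fibre $\one[1]$. So $R(x^*)=R(\one^*)\otimes_{R(\one[1])}k$. Here $R(\one[1])$ is the exterior algebra on $\epsilon_1$, and $R(\one^*)$ is free over it on the $\epsilon_{2j}$. Thus $\epsilon_{2j}$ maps to a basis of $R_{2j}(x^*)$.
\end{proof}

\subsection{The stacks $\cT$ and $\cB_n$}\label{stacks}

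Let $\cW$ be the stack of all vector bundles $W$ of rank $n$ with $\chi(W)=0$. On it consider the complexes
$$
\fB=\RG((\Sym^2W)^\vee\otimes K),\qquad \fL=\RG(W^\vee\otimes K).
$$
In characteristic two the Cartier operator, which is the trace of the relative Frobenius, gives for any family $F$ a map
\begin{equation}\label{cartier}
\RG(F^{(2)}\otimes K)\to\RG(F\otimes K)^{(2)}.
\end{equation}
Restricting a symmetric form to the diagonal gives a surjection $(\Sym^2W)^\vee\to(W^\vee)^{(2)}$. Together these define $\gamma:\fB\to\fL^{(2)}$. It comes from surjections of sheaves on a curve, so it is onto on $H^1$, and $\fib(\gamma)$ has amplitude $[0,1]$. Put
$$
y(W)=\begin{cases}(0,\fB^\vee,0)&\text{for even }m,\\ (\fL^\vee,\fB^\vee,\gamma^\vee)&\text{for odd }m,\end{cases}
\qquad\quad \cT=\Spec_\cW R(y(W)).
$$
Lemma \ref{dual} applies to $y(W)$. The derived stack $\cT$ parametrises pairs $(W,b)$ for even $m$, and triples $(W,b,\lambda)$ with $\gamma(b)=\lambda^{(2)}$ for odd $m$. We define $\cB_n\subset\cT$ to be the open substack where $b$ is nondegenerate and $W$ is semistable.

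On $\cB_n$ the discriminant trivialises $(\det W_z)^2$ for each $z\in C$. Hence $M_{\xi\alpha^2}\cong M_\xi$ there, and on this side too we may increase $d=\deg\xi$.

Here is a concrete model over a quasi-compact open subset of $\cW$. Allow $b$ and $\lambda$ to have poles along $2\Delta$ and $\Delta$ respectively, for a large divisor $\Delta$ not containing $p$. Taking polar parts represents $\fB$ and $\fL$ by complexes of vector bundles $B^0\to B^1$ and $L^0\to L^1$, and the maps $\gamma:B^i\to(L^i)^{(2)}$ are onto. Put
$$
\begin{array}{lll}
\widetilde\cT=B^0,&G=B^1&\text{for even }m,\\[2pt]
\widetilde\cT=B^0\times_{(L^0)^{(2)}}L^0,&G=L^1\oplus\ker(B^1\to(L^1)^{(2)})&\text{for odd }m.
\end{array}
$$
Then $\widetilde\cT$ is smooth. For even $m$, $\cT$ is the derived zero locus of a section of $G$ on $\widetilde\cT$. For odd $m$ it is obtained by taking two such zero loci in succession, one for each summand of $G$. In both cases $\cO_\cT$ is a finite extension of shifts of summands of $\Lambda^\bullet G^\vee$. In particular $\cO_{\cB_n}$ is a bounded complex.

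\subsection{Removing degenerate forms and unstable bundles}\label{weights}

Let $q:\cW^{ss}\to\cU$ be the map from the semistable locus to its coarse moduli space.

\begin{prop}\label{quant}
Let $r\ge2$ and $d>(n+1)(g-1)$. Let $M$ be the tensor product of $M_\xi$ with a line bundle pulled back from the Picard scheme by $W\mapsto\det W$. Then
$$
\RG(\cT,M)=\RG(\cB_n,M).
$$
The same holds after restricting both stacks over $q^{-1}(\Omega)$, for any open $\Omega\subset\cU$.
\end{prop}

\begin{proof}
Since $\chi(W)=0$, a form which is generically nondegenerate is nondegenerate. So each point outside $\cB_n$ has a canonical filtration $0\ne W_1\subset W_0\subset W$ of one of two kinds.
\begin{itemize}
\item[(a)] If $b$ is degenerate, $W_1$ is its kernel and $W_0=W$.
\item[(b)] If $b$ is nondegenerate, the Harder--Narasimhan filtration of $W$ is self-dual. We take $W_1$ to be its first step and $W_0=W_1^\perp$.
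\end{itemize}
In both cases $b(W_1,W_0)=0$, and so $\lambda(W_1)=0$. Write $h$ for the rank of $W_1$, $c=\chi(W_1)$ and $W'=W_0/W_1$. In case (a), $W'$ embeds in $W'^\vee\otimes K$, so $c\ge0$. In case (b), $c>0$.

A \emph{stratum} $\Sigma$ is given by fixing $(h,c)$ in case (a), or the Harder--Narasimhan type in case (b). Starting from $\cB_n$, add the strata (b) by increasing polygon, and then the strata (a) in lexicographic order. Each stage is open in $\cT$. Cohomology takes increasing unions to homotopy limits, so it suffices to prove that the local cohomology $\RG_\Sigma(M)$ vanishes. For the same reason we may restrict $\Sigma$ by asking that the associated graded of $W$ lie in a given quasi-compact open substack of graded bundles. This covers the last assertion too: if $W$ is semistable then $c=0$, and $W$ is S-equivalent to its associated graded.

Now use the model $\widetilde\cT$. Let $\widetilde\Sigma$ parametrise filtered bundles of the given type with meromorphic $b,\lambda$ such that $b(W_1,W_0)=0$ and $\lambda(W_1)=0$. We require that $b$ be generically nondegenerate on $W'$ in case (a), and nondegenerate at $p$ in case (b). For large $\Delta$ this stack is smooth. It is locally closed in $\widetilde\cT$: the filtration is recovered from a flattening stratum of $\operatorname{coker}b$ in case (a), and from a Harder--Narasimhan stratum in case (b). Its intersection with $\cT$ is the set $\Sigma$.

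Let $\cN$ be the normal bundle of $\widetilde\Sigma$. Filtering local cohomology by order of pole, we are reduced to showing that the bundles
\begin{equation}\label{pieces}
M\otimes\Lambda^iG^\vee\otimes\det\cN\otimes(\Sym^j\cN^\vee)^\vee
\end{equation}
have no cohomology on $\widetilde\Sigma$.

Give $W_1$, $W'$, $W/W_0$ the weights $1,0,-1$. The Rees construction degenerates each point of $\widetilde\Sigma$ to its associated graded. It defines a morphism $\rho:[\mathbb A^1/\mathbb G_m]\times\widetilde\Sigma\to\widetilde\Sigma$ which is the identity at $1$, the coordinate function on $\mathbb A^1$ having weight $-1$. Suppose that a vector bundle $F$ has only negative weights at graded points. Then $\rho^*F$ is locally a graded module with no part of weight zero, so it has no cohomology. As $\RG(F)$ is a retract of $\RG(\rho^*F)$, it vanishes too. So it remains to bound the weights of (\ref{pieces}).

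The weights of $\cN$ are $\le0$, and its negative part is that of the tangent complex of $\widetilde\cT$. Hence the last three factors of (\ref{pieces}) have total weight at most $w=\sum_{i<0}i\chi_i$. Here $\chi_i$ is the rank of the part of weight $i$ in
$$
T_{\widetilde\cT}-G=\fB-\RG(\End W)\qquad(\text{plus }\fL-\fL^{(2)}\text{ if $m$ is odd}).
$$
Since $\chi(W_1^\vee\otimes K)=-c$, the extra term for odd $m$ contributes $c-2c\le0$ to $w$, and we may ignore it.

In case (a), Riemann--Roch gives
\begin{align*}
\chi_{-1}&=\chi(W_1^\vee\otimes W'^\vee\otimes K)-\chi(W_1^\vee\otimes W')=2hc,\\
\chi_{-2}&=\chi((\Sym^2W_1)^\vee\otimes K)=-(h+1)c-\tfrac12h(h+1)(g-1).
\end{align*}
The weight of $M$ is $-rc-hd$. The total is at most
$$
-(r-2)c-h\bigl(d-(h+1)(g-1)\bigr)<0.
$$

In case (b), $W/W_0\cong W_1^\vee\otimes K$, and one finds
$$
\chi_{-1}=-\chi(W_1^\vee\otimes W')\ge0,\qquad \chi_{-2}=-\chi(\Lambda^2W_1^\vee\otimes K)\ge0,
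$$
as both bundles have degree $\le0$. So $w\le0$, while $M$ has weight $-2rc<0$.
\end{proof}

From now on $N=nd$ and $\Psi=R_N(y(W))$. Scalar automorphisms of $W$ act on $M$ with weight $-N$ and on $R_j(y(W))$ with weight $j$. Only weight zero contributes to cohomology, so
\begin{equation}\label{Y}
H^i(\cB_n,M)=H^i(\cT,M)=H^i(\cW,M\otimes\Psi).
\end{equation}

\section{Isotropic subbundles and sheaves with torsion}

We now give a formula like (\ref{Y}) for the Clifford side. For a family $Q$ of connective perfect complexes on $C$, over any derived base, put $\fE=\RG(\Lambda^2Q\otimes K)$. For even $m$ let $x(Q)=(0,\fE,0)$. For odd $m$ let $x(Q)=(\fa,\fe,u)$, where $\fa=\RG(Q\otimes K)$ and $\fe$ is the homotopy push-out of
$$
\RG(\Sym^2Q\otimes K)\longleftarrow\RG(Q^{(2)}\otimes K)\longrightarrow\fa^{(2)}.
$$
The right-hand arrow is (\ref{cartier}). The triangle $Q^{(2)}\to\Sym^2Q\to\Lambda^2Q$ shows that $\cone(u)=\fE$. Whenever $x(Q)$ is connective we put
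$$
\Phi(Q)=R_N(x(Q)).
$$
This is functorial for \emph{all} morphisms $Q\to Q'$ and commutes with base change. Scalars act on it with weight $N$.

Take $Q=U[1]$, where $U=W^\vee$. Then $\Lambda^2Q=\Gamma^2(U)[2]$, so $\fE=\fB[2]$. In characteristic two the triangle above is a rotation of the exact sequence $0\to\Lambda^2U\to\Gamma^2U\to U^{(2)}\to0$. So for odd $m$, $\fa=\fL[1]$ and $\fe=\fib(\gamma)[2]$. In either case $x(U[1])=y(W)^*$, and lemma \ref{dual} gives a perfect pairing
\begin{equation}\label{pair}
\Psi\otimes\Phi(U[1])\to\cO[N].
\end{equation}

Next let $\cQ$ be the stack of \emph{coherent} sheaves $Q$ of rank $r$ and degree $d$ such that $Q(-p)$ is globally generated and has no $H^1$. It is smooth and quasi-compact. On it $\fa$ is a vector bundle. The underived sheaf $\Lambda^2Q$ has no maps to $\cO$, and the only other cohomology sheaf of the derived $\Lambda^2Q$ is a torsion sheaf in degree $-1$. So $\fE$ has Tor-amplitude $[-1,0]$. Hence
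$$
\cY=\Spec_\cQ R(x(Q))
$$
is quasi-smooth, that is, locally a derived zero locus in a smooth stack.

Let $\cY^\circ\subset\cY$ be the part where $Q$ is locally free. By Serre duality, a point of $\cY^\circ$ over $Q$ is a class in $H^1(\Lambda^2Q^\vee)$ for even $m$. For odd $m$ it is a torsor under the group (\ref{unip}), because the Cartier operator is dual to Frobenius. Thus $\cY^\circ$ is an open substack of $\cS_m^d$. Its complement lies over the bundles $Q$ having a quotient of slope $\le2g$, so has codimension $\ge2$ for $d\gg0$.

\begin{prop}\label{lci}
The stack $\cY$ is an ordinary, integral, local complete intersection, and $\cY\setminus\cY^\circ$ has codimension $\ge2$.
\end{prop}

\begin{proof}
A quasi-smooth stack of the expected dimension is an ordinary local complete intersection. So it is enough to show that $\cY\setminus\cY^\circ$ has dimension at most $\dim\cY^\circ-2$.

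Fix the type of the torsion $T\subset Q$. Say it has length $l>0$ and is supported at $s$ points, and let $e$ be the length of the underived $\Lambda^2T$. Then $\dim\End T=l+2e$, so these sheaves have codimension $rl+l+2e-s$ in $\cQ$. Writing $Q$ as the sum of $T$ and a bundle, we see that $h^0(\fE)$ exceeds its generic value by $l+e$. The fibre dimension of $\cY$ jumps by at most this amount. So the preimage in $\cY$ has codimension at least
$$
rl+e-s\ge(r-1)l.
$$
This is $\ge2$ unless $m=5$ and $l=1$.

In that case let $v$ generate $T$, and let $z$ be a local parameter at its support. The section $v^{(2)}\otimes z\,dz$ of $Q^{(2)}\otimes K$ maps to zero in $\Sym^2Q\otimes K$, and (\ref{cartier}) takes it to $(v\,dz)^{(2)}\ne0$. So the nonzero linear function $v\,dz\in\fa$ is nilpotent on the fibre of $\cY$. This lowers the dimension by one more.
\end{proof}

Let $L$ be the tensor product of $D(Q\otimes\kappa)^n$ with the pull-back by $Q\mapsto\det Q$ of a line bundle $L'$ on $J^d$. Scalars act on $L$ with weight $-N$, so $H^i(\cQ,L\otimes\Phi)=H^i(\cY,L)$. By propositions \ref{lci} and \ref{descent} and by (\ref{PQ}), for $d\gg0$ we obtain
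\begin{equation}\label{X}
\begin{aligned}
H^i(\cQ,L\otimes\Phi)&=0\qquad\text{for }i<0,\\
H^0(\cQ,L\otimes\Phi)&=H^0(\cA^d_m,\cP^n\otimes\Nm^*L').
\end{aligned}
\end{equation}

\section{Constructing the isomorphism}

\subsection{The kernel}\label{kernel}

We continue to write $U=W^\vee$. On $\cW\times\cQ$ the complex $\cH=R\Hom(U,Q)$ has amplitude $[0,1]$ and rank $N$. Put
$$
\DD(U,Q)=\det\cH^\vee=D(W\otimes Q).
$$
There is a canonical map $\Lambda^N\cH^\vee\to\det\cH^\vee$. It factors through $\Lambda^NH^0(\cH^\vee)$, and if $\cH^\vee=[E_1\to E_0]$ it is the wedge product with the image of $\det E_1$.

The derived stack $\Spec\Sym(\cH^\vee[1])$ parametrises morphisms $U[1]\to Q$. Apply $\Phi$ to the universal morphism and take the component of degree $N$. Since $\Sym^N(\cH^\vee[1])=\Lambda^N(\cH^\vee)[N]$, we obtain
$$
\sigma:\ \Phi(U[1])\longrightarrow\Lambda^N(\cH^\vee)\otimes\Phi(Q)[N]\longrightarrow\DD\otimes\Phi(Q)[N].
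$$
By (\ref{pair}) we may view $\sigma$ as a section of $(\Psi\boxtimes\Phi)\otimes\DD$, that is, as a section of $\DD$ on $\cT\times\cY$.

\begin{lemm}\label{pfaff}
Let $m$ be even. Where $Q$ is locally free and $H^1(W\otimes Q)=0$, the section $\sigma$ is, up to sign, the Pfaffian of $E\otimes W$.
\end{lemm}

\begin{proof}
Here $\cH=H^0(W\otimes Q)$ is a vector bundle. Let $e\in H^1(\Lambda^2Q^\vee)$ define $E$. Then $\RG(E\otimes W)$ is represented by the coboundary $\cH\to\cH^\vee$. This is the alternating form $\omega(\phi,\psi)=\langle e,(\phi\wedge\psi)(b)\rangle$, and the Pfaffian of $E\otimes W$ is that of $\omega$.

Applying $\RG(\Lambda^2(-)\otimes K)$ to the universal morphism gives the map $\fB[2]\to\Lambda^2(\cH^\vee)[2]\otimes\fE$ which sends $(b,e)$ to $\omega$. If $N=2j$, then $\sigma$ is its $j$-th symmetric power, followed by multiplication in $\Sym(\cH^\vee[1])$. By d\'ecalage this multiplication is a map $\Gamma^j\Lambda^2\cH^\vee\to\Lambda^N\cH^\vee$. It is defined over $\mathbb Z$ and extends the wedge product, so it sends the $j$-th divided power of $\omega$ to $\omega^j/j!$, the Pfaffian. For odd $N$ both sides are zero.
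\end{proof}

The bundle $\DD$ is not an external product, and we correct it as in \cite{MO}. Choose a line bundle $\zeta$ such that $\det U\otimes\det Q\otimes\zeta$ has degree $g-1$. Let $\vartheta(U,Q)$ be the corresponding pull-back of the theta bundle of $J^{g-1}$, with its canonical section $\theta(U,Q)$. For families of vector bundles one has
$$
D(F\otimes F')\cong D(F)^{\operatorname{rk}F'}\otimes D(F')^{\operatorname{rk}F}\otimes\langle\det F,\det F'\rangle^{-1},
$$
where $\langle\ ,\ \rangle$ is the Deligne pairing \cite[\S7]{D}. The pairings occurring in $\DD$ and $\vartheta$ are inverse to each other. Since sheaves with torsion have codimension $r\ge2$ in $\cQ$, it follows that
\begin{equation}\label{box}
\DD\otimes\vartheta\cong M\boxtimes L\qquad\text{on }\cW\times\cQ.
\end{equation}
Here $M$ is $M_\xi\otimes\vartheta$ with $\det Q$ set equal to $\xi$, and $L$ is $D(Q\otimes\kappa)^n\otimes\vartheta$ with $\det W$ set equal to $\kappa^n$. So (\ref{Y}) and (\ref{X}) apply, and $L'$ is a translate of the theta bundle which moves with $\zeta$. Put
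$$
Y^i=H^i(\cW,M\otimes\Psi),\qquad X^i=H^i(\cQ,L\otimes\Phi).
$$
The stack $\cW$ is smooth and $\Psi$ has bounded Tor-amplitude. In any given range of degrees we may therefore replace $\cW$ by a quasi-compact open subset whose complement has large codimension. The K\"unneth formula then gives a finite sum
\begin{equation}\label{kun}
\sigma\theta=\sum_\nu t_\nu\boxtimes s_\nu,\qquad t_\nu\in Y^{-i_\nu},\quad s_\nu\in X^{i_\nu},\quad i_\nu\ge0.
\end{equation}
Let $\tau\in Y^0\otimes X^0$ be the sum of the terms with $i_\nu=0$.

\subsection{The Quot scheme}

\begin{prop}\label{perfect}
For $d\gg0$, the spaces $X^0$ and $Y^0$ are finite-dimensional and $\tau$ is nondegenerate. Given $i>0$, we also have $Y^i=0$ for $d\gg0$.
\end{prop}

\begin{proof}
Let $V$ be a general vector bundle of rank $r+n$ and degree $d-n(g-1)$. It is semistable, and $H^0(\det V\otimes\zeta)=0$. Let $Z$ be the Quot scheme of sequences
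$$
0\to U\to V\to Q\to0
$$
with our ranks and degrees, and let $\delta:Q\to U[1]$ be the boundary map. Both $\mu(V)-\mu(U)$ and $\mu(Q)-\mu(V)$ tend to infinity with $d$. In particular $V(-p)$ is globally generated with no $H^1$, so $Z$ maps to $\cW\times\cQ$.

The stack of all such sequences, with $V$ varying, is smooth. Its tangent complex relative to the stack of bundles $V$ is $R\Hom(U,Q)$. By generic flatness, $Z$ is a projective local complete intersection of pure dimension $N$, with $\omega_Z=\DD(U,Q)$. The section $\theta$ vanishes nowhere on $Z$, so by (\ref{box}) it identifies $\omega_Z$ with $M\otimes L$. Using (\ref{pair}) and the trace $\int_Z:H^N(Z,\omega_Z)\to k$, define
$$
\langle t,s\rangle=\int_Z t\cdot\Phi(\delta)s,\qquad t\in Y^i,\ s\in X^{-i}.
$$
We extend this by zero to other pairs of degrees. We shall prove that, up to the signs of the terms,
\begin{equation}\label{repro}
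s=\sum_\nu\langle t_\nu,s\rangle s_\nu\quad(s\in X^0),\qquad\quad t=\sum_\nu\langle t,s_\nu\rangle t_\nu\quad(t\in Y^i).
\end{equation}
These identities imply the proposition. In degree zero they say that both maps $(Y^0)^\vee\to X^0$ and $(X^0)^\vee\to Y^0$ defined by $\tau$ are onto. For $i>0$ the second gives $t=0$, as no $t_\nu$ has positive degree.

\medskip\noindent\emph{The first identity.} Let $Q'$ range over the semistable bundles in $\cQ$. Then $\Ext^1(V,Q')=0$, so the maps $f:V\to Q'$ form a vector bundle $\cF$. On $Z\times\cF$ the spaces $\Hom(U,Q')$ form a vector bundle of rank $N$, with a section $f|_U$. Let $\cK$ be its Koszul complex. On the derived zero locus, $f$ factors through a map $Q\to Q'$. Apply $\Phi$ to this map and project $\cK$ onto its term of degree $-N$. This gives
$$
\alpha:\ \Phi(Q)\longrightarrow\cK\otimes\Phi(Q')\longrightarrow\DD(U,Q')\otimes\Phi(Q')[N].
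$$

We claim that \emph{$\alpha$ is independent of $f$}. Expand it into parts homogeneous in $f$. Scalar automorphisms of $Q'$ act trivially on the source, and with weight $-N+N=0$ on the target. They act with weight $-j$ on polynomials of degree $j$ in $f$. So only the part with $j=0$ can be nonzero.

At $f=0$ the derived zero locus is the stack of morphisms $U[1]\to Q'$, and $Q\to Q'$ is $\delta$ followed by the universal morphism. Therefore
$$
\alpha=\pm\,\sigma(U,Q')\circ\Phi(\delta).
$$
By (\ref{box}), $\theta(U,Q')\,\alpha(s)$ is a class of degree $N$ with values in $\omega_Z\boxtimes(L\otimes\Phi)$. By (\ref{kun}) its integral over $Z$ is $\pm\sum\langle t_\nu,s\rangle s_\nu$.

We compute the same integral over the open set $\cF^\circ$ of surjective $f$. This set is dense, since $V^\vee\otimes Q'$ is globally generated and non-surjective matrices have codimension $n+1\ge2$. Over $\cF^\circ$ the equation $f|_U=0$ says that $U=\ker f$, as the two sheaves have the same rank and degree. So the zero scheme is the graph of a morphism $\cF^\circ\to Z$. The graph lies in the smooth locus of $Z$, because $\Ext^1(U,Q')=0$. Along it $Q\to Q'$ is the tautological isomorphism, and the derivative of the section is the identity of $T_Z=\Hom(U,Q)$.

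Thus $\cK$ resolves the graph, and $\alpha$ is restriction to the graph followed by its Gysin map. The Gysin map of a section, followed by the trace, is the identity up to the usual sign. The factor $\theta(U,Q')$ cancels on the graph against the one used to identify $\omega_Z$. So the integral is $\pm s$. This proves the identity over a dense open subset of the integral stack $\cY$, hence everywhere.

\medskip\noindent\emph{The second identity.} Now let $U'$ range over the duals of semistable bundles in $\cW$, and let $\cF$ be the vector bundle of maps $f:U'\to V$. On $Z\times\cF$ the composite $U'\to V\to Q$ is a section of the rank $N$ bundle $\Hom(U',Q)$. On its derived zero locus $f$ factors through $U$. As before we obtain
$$
\alpha:\ \Phi(U'[1])\longrightarrow\DD(U',Q)\otimes\Phi(U[1])[N].
$$
Scalar automorphisms of $U'$ act with weight $N$ on both sides. So $\alpha$ is independent of $f$, and setting $f=0$ gives $\alpha=\pm\Phi(\delta)\circ\sigma(U',Q)$. Apply the transpose of $\alpha$ to $t$, multiply by $\theta(U',Q)$, and integrate over $Z$. The result is $\sum\pm\langle t,s_\nu\rangle t_\nu$.

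Over the open set $\cF^\circ$ where $f$ is injective as a map of sheaves, the zero scheme is again a graph, namely $U=f(U')$. There the integral is $\pm t$, exactly as above. By (\ref{Y}) it remains to see that
$$
H^i(\cB_n,M)\to H^i(\cB_n\times_\cW\cF^\circ,M)
$$
is injective. With $\cF$ in place of $\cF^\circ$ this is clear, by the zero section.

Given $e$, for $d\gg0$ the values of $f$ at $e$ fixed points of $C$ can be prescribed freely. A non-injective $f$ drops rank at all of them. So $\cF\setminus\cF^\circ$ has codimension $\ge e$ in every fibre. The complex $\cO_{\cB_n}$ lies in degrees $\ge-e_0$, with $e_0$ independent of $d$. Hence the local cohomology of $M$ along $\cF\setminus\cF^\circ$ vanishes in degrees less than $e-e_0$. Taking $e>i+e_0$ finishes the proof.
\end{proof}

\subsection{Fixing the spinor norm}

\begin{proof}[Proof of theorem \ref{main}]
We may assume that $\xi$ is general of degree $d\gg0$. The bounds on $d$ above do not involve $\zeta$, and we now choose $\zeta$ general. On $\cB_n$ we have $(\det W)^2\cong K^n$, so $\det W$ takes finitely many values. Hence $\theta$, with $\det Q=\xi$, vanishes nowhere on $\cB_n$. Dividing by it and using (\ref{Y}), we get
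$$
Y^i\cong H^i(\cB_n,M_\xi).
$$
The right-hand side is unchanged when $\xi$ is multiplied by a square. So it vanishes for all $i>0$, by proposition \ref{perfect}.

Let $H=H^0(\cM^\xi(\Spin_m),\cP^n)$, and let $\cV$ be the direct image of $\cP^n$ under $\Nm:\cA^d_m\to J^d$. By (\ref{X}), $X^0=H^0(J^d,\cV\otimes L')$. Pull back along the $J[2]$-torsor $J\to J^d$, $\alpha\mapsto\xi\alpha^2$. Twisting by $\alpha$ identifies the pull-back of $\cA^d_m$ with $\Nm^{-1}(\xi)\times J$, and $\cP$ comes from the first factor. This factor is $\cM^\xi$ modulo rescaling of the isomorphism $\Nm\cong\xi$, and rescaling acts trivially on $H$.

So $\cV$ pulls back to $H\otimes\cO_J$, and is associated with a representation of the finite commutative group scheme $J[2]$ on $H$. Such a representation is a union of successive extensions of characters. Therefore $\cV$ is a union of successive extensions of line bundles $A$ taken from a finite subset of $\operatorname{Pic}^0(J^d)$.

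Each $A\otimes L'$ has no $H^1$ and a one-dimensional space of sections. As $\zeta$ is general, a nonzero section does not vanish at $\xi$. By induction on the length of the extension, evaluation at $\xi$ is an isomorphism $X^0\to H$.

Thus $\tau$ becomes a nondegenerate tensor in $H^0(\cB_n,M_\xi)\otimes H$, which is the required isomorphism. Consider a Clifford bundle coming from a point $z\in\cY^\circ$ with $\det Q=\xi$, as the general one does. Restriction to $z$ kills the terms of (\ref{kun}) with $i_\nu>0$. So the isomorphism carries evaluation at this bundle to the section $\sigma(\,\cdot\,,z)$. For even $m$ and semistable $Q$, this is the Pfaffian of $E\otimes W$ by lemma \ref{pfaff}.
\end{proof}

\section{Numerology}

\subsection{Examples}

\begin{ex}
\emph{Level two, $m$ even, characteristic not two.} Here $\cB_2$ is smooth. Write $\det W=K\otimes\eta$. If $\eta=0$ then $W=A\oplus KA^{-1}$ with $A\in J^{g-1}$. Otherwise $W$ is the direct image of a line bundle of norm $K$ on the double cover, that is, of a point of $P_\eta\cup P_\eta^-$. So $\cB_2$ is a $\mu_2$-gerbe over the stack quotient of these varieties by their canonical involutions.

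The bundle $D(W)$ pulls back to $2\Xi_\eta$, and so $M_\xi$ pulls back to $m\Xi_\eta$. Changing $\xi$ from $\cO$ to $\cO(p)$ twists $M_\xi$ by $\det W_p^{-1}$, which reverses the sign of the involution. Hence $H^0(\cB_2,M_\xi)$ is the sum of the spaces of even theta functions when $\deg\xi$ is even, and of odd ones when $\deg\xi$ is odd. Theorem \ref{main} gives (\ref{ox}), and by lemma \ref{pfaff} the maps are those of \cite{O}.
\end{ex}

\begin{ex}
\emph{Level one, characteristic two.} For even $m$, $\cB_1$ is a $\mu_2$-gerbe over the non-reduced scheme of theta characteristics. So $h^0(\cM^+,\cP)=2^{2g}$ and $h^0(\cM^-,\cP)=0$.

To see the effect of $\lambda$ for odd $m$, take $C$ ordinary of genus 2. The stack $\cB_1$ has the expected dimension, so it is not derived. There are four theta characteristics, each with local ring $k[u,v]/(u^2,v^2)$. One is the sheaf of locally exact differentials, which has no sections. It contributes 4 to $h^0(\cM^+,\cP)$ and nothing to $h^0(\cM^-,\cP)$.

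At each of the other three, $\gamma(b)\ne0$. So $\lambda$ is a nonzero section, which confines $W$ to the theta divisor and leaves a scheme of length 2. Over that scheme the choices of $\lambda$ form a torsor under the automorphism group $\mu_2$. Each of the three therefore contributes 2 for either parity. The totals, 10 and 6, are the numbers of even and odd theta characteristics in characteristic zero.
\end{ex}

\subsection{Level two in characteristic two}

\begin{proof}[Proof of theorem \ref{asym}]
Fix the parity of $m$, and fix $\xi$ of large degree. The bundle $D(W)$ descends to the ample theta bundle $\mathcal L$ on $\cU$. So $M_\xi=M'\otimes\mathcal L^{r-2}$, with $M'$ independent of $m$. Let $\mathcal G^i$ be the $i$-th direct image of $M'$ under $\cB_2\to\cU$.

By the last assertion of proposition \ref{quant}, taken with $r=2$, we have $\mathcal G^i=R^iq_*(M'\otimes\Psi)$. These sheaves vanish for $i\ll0$. They are coherent by a theorem of Touz\'e and van der Kallen \cite{TK}: if a reductive group $G$ acts on a finitely generated algebra $A$, and compatibly on a finite $A$-module, then each cohomology group of the module is finite over $A^G$. Theorem \ref{main} and Serre vanishing now give
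$$
h^0(\cM^\xi(\Spin_m),\Theta)=\chi(\cU,\mathcal G^0\otimes\mathcal L^{r-2})\qquad\text{for }m\gg0.
$$
It remains to find the components of dimension $3g-3$ in the support of $\mathcal G^0$, with their multiplicities.

On $\cB_2$ we have $\det W=K\otimes\eta$ with $\eta\in J[2](k)$, and $W\cong W^\vee\otimes K\cong W\otimes\eta$. For $\eta\ne0$ this confines $W$ to a proper closed subset of the irreducible variety of bundles with that determinant, since a general sum of two line bundles does not satisfy it. That subset has dimension at most $3g-4$.

For $\eta=0$, consider the open set where $W$ is stable, $H^0(W)=0$ and $\Hom(W^{(2)},K)=0$. It meets the locus $\det W=K$, since the last two conditions hold for $A\oplus KA^{-1}$ with $A$ general. There $\fL=0$, so $\lambda$ plays no role. In any family over an ordinary scheme, $w\mapsto b(w,w)$ is a map $W^{(2)}\to K$, and hence vanishes. So $b$ is alternating, and is just an isomorphism $\det W\cong K$.

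Over this open set the ordinary stack underlying $\cB_2$ is therefore a $\mu_2$-gerbe over an open subset of the smooth part of $\mathcal{SU}_C(2,K)\cong\mathcal{SU}_C(2)$. The group $\mu_2$ is linearly reductive, so the negative cohomology sheaves of $\cO_{\cB_2}$ do not contribute to $\mathcal G^0$. It acts trivially on $M'$, whose weight $-2d$ is even. Thus $\mathcal G^0$ is generically a line bundle on $\mathcal{SU}_C(2,K)$, and the rest of its support has dimension at most $3g-4$. Its Hilbert polynomial has the asserted form.
\end{proof}

\begin{thebibliography}{CHS}

\bibitem[Bea]{Bea} A. Beauville, Orthogonal bundles on curves and theta functions, Ann. Inst. Fourier 56 (2006), 1405--1418.

\bibitem[Bel]{Bel} P. Belkale, Orthogonal bundles, theta characteristics and the symplectic strange duality, arXiv:0808.0863.

\bibitem[CHS]{CHS} C. C\'ordova, P.-S. Hsin, N. Seiberg, Global symmetries, counterterms, and duality in Chern--Simons matter theories with orthogonal gauge groups, arXiv:1711.10008.

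\bibitem[D]{D} P. Deligne, Le d\'eterminant de la cohomologie, Contemp. Math. 67 (1987), 93--177.

\bibitem[HL]{HL} D. Halpern-Leistner, Derived $\Theta$-stratifications and the $D$-equivalence conjecture, arXiv:2010.01127.

\bibitem[I]{I} L. Illusie, Complexe cotangent et d\'eformations I, Lecture Notes in Math. 239, Springer, 1971.

\bibitem[LS]{LS} Y. Laszlo, C. Sorger, The line bundles on the moduli of parabolic $G$-bundles over curves and their sections, Ann. Sci. \'Ecole Norm. Sup. 30 (1997), 499--525.

\bibitem[MO]{MO} A. Marian, D. Oprea, The level-rank duality for non-abelian theta functions, Invent. Math. 168 (2007), 225--247.

\bibitem[MW]{MW} S. Mukhopadhyay, R. Wentworth, Generalized theta functions, strange duality, and odd orthogonal bundles on curves, arXiv:1608.04990.

\bibitem[MZ]{MZ} S. Mukhopadhyay, H. Zelaci, Conformal embedding and twisted theta functions at level one, MPIM preprint 2018 (39).

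\bibitem[Mu]{Mu} D. Mumford, Theta characteristics of an algebraic curve, Ann. Sci. \'Ecole Norm. Sup. 4 (1971), 181--192.

\bibitem[O]{O} W.M. Oxbury, Spin Verlinde spaces and Prym theta functions, arXiv:alg-geom/9602008.

\bibitem[PR]{PR} C. Pauly, S. Ramanan, A duality for Spin Verlinde spaces and Prym theta functions, J. London Math. Soc. 63 (2001), 513--532.

\bibitem[SS]{SS} G. Scheja, U. Storch, \"Uber Spurfunktionen bei vollst\"andigen Durchschnitten, J. Reine Angew. Math. 278/279 (1975), 174--190.

\bibitem[T]{T} C. Teleman, The quantization conjecture revisited, Ann. of Math. 152 (2000), 1--43.

\bibitem[TK]{TK} A. Touz\'e, W. van der Kallen, Bifunctor cohomology and cohomological finite generation for reductive groups, Duke Math. J. 151 (2010), 251--278.

\end{thebibliography}

\end{document}
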